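\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,amscd}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarkintro}[theoremintro]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
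\newcommand{\sT}{\mathcal T}
\newcommand{\sW}{\mathcal W}
\newcommand{\bA}{\mathbf A}
\newcommand{\KM}{\mathbf K^{\rm M}}
\newcommand{\KMW}{\mathbf K^{\rm MW}}
\newcommand{\piA}{\boldsymbol\pi^{\A^1}}
\newcommand{\piR}{\boldsymbol\pi^{R}}
\newcommand{\LA}{L_{\A^1}}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Grat}{G_{\rm rat}}
\newcommand{\Gloc}{G_{\rm loc}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The $\A^1$-fundamental group of a reductive group]
{The $\A^1$-fundamental group of an arbitrary reductive group in characteristic zero}
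\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F42, 20G15}

\begin{abstract}
Morel and Sawant computed the $\A^1$-fundamental group of a split reductive group. We treat all reductive groups over a field of characteristic zero, anisotropic groups included. For a simply connected group which is $\A^1$-connected, the answer is the sheaf of zero-cycles with coefficients in $\KMW_2$ on the variety of long root lines. For an arbitrary simply connected group, this formula holds up to two birational sheaves of higher $R$-equivalence classes, and an example shows that a correction is necessary. The proof uses the moduli of torsors on the projective line and a see-saw principle for Beilinson--Drinfeld Grassmannians.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article computes the sheaf $\piA_1(G)$ for a reductive group $G$ that need not be split, or even isotropic. Morel and Sawant settled the split case \cite[Theorem 1]{MS}: if $G$ is split, almost simple and simply connected, then $\piA_1(G)$ is $\KMW_2$ in the symplectic case and $\KM_2$ in every other case. We work over a field $k$ of characteristic zero and impose no condition on the group.

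Let $G$ be semisimple and simply connected. The answer has two ingredients. The first comes from the \emph{adjoint variety} $X\subset\P(\mathfrak g)$, whose geometric points are the lines spanned by long root vectors of the simple factors of $G$. It is smooth and projective, and it has no rational point if $G$ is anisotropic. Let $\bA_G$ be the strictly $\A^1$-invariant sheaf characterized by
\begin{equation}\label{eq:A}
\Hom(\bA_G,M)=H^0\big(X,M_{-2}(\sO(1))\big)
\end{equation}
for all strictly $\A^1$-invariant sheaves $M$. Its sections over a field $F$ form the group of twisted Milnor--Witt zero-cycles (Proposition \ref{prop:cycles}):
\begin{equation}\label{eq:cycles}
\bA_G(F)={\rm Coker}\Big(\bigoplus_{y\in (X_F)_{(1)}}\!\!\KMW_3\big(F(y),\omega_{y/F}\otimes\sO(1)\big)\xrightarrow{\ \partial\ }\bigoplus_{x\in (X_F)_{(0)}}\!\!\KMW_2\big(F(x),\sO(1)\big)\Big).
\end{equation}
The second ingredient extends Manin's $R$-equivalence. Let $\hD^n_F$ be the semilocalization of the algebraic simplex $\Delta^n_F$ at its vertices. Define birational sheaves $\piR_i(G)$ by
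\[
\piR_i(G)(Y)=\pi_i\,G(\hD^\bullet_{k(Y)})\qquad(Y\text{ smooth and connected}),
\]
so that $\piR_0(G)(F)=G(F)/R$.

\begin{theoremintro}\label{thm:main}
Let $G$ be a semisimple, simply connected group over a field of characteristic zero.
\begin{enumerate}
\item[(a)] There is a canonical exact sequence of strictly $\A^1$-invariant sheaves
\[
\piR_2(G)\to\bA_G\to\piA_1(G)\to\piR_1(G)\to0 .
\]
In particular, $\piA_1(G)_{-1}\cong(\bA_G)_{-1}$.
\item[(b)] If $G$ is $\A^1$-connected, then all the $\piR_i(G)$ vanish, and $\bA_G\xrightarrow{\simeq}\piA_1(G)$.
\end{enumerate}
\end{theoremintro}

The group $G$ is $\A^1$-connected exactly when $G(F)/R=1$ for all fields $F\supset k$. This holds for every stably rational group, for instance for quasi-split groups, for groups of type $G_2$ and for the compact groups ${\rm SU}(n)$ and ${\rm Sp}(n)$. The reductive case reduces to the simply connected one.

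\begin{corollaryintro}\label{cor:red}
Let $G$ be a reductive group over a field of characteristic zero, and let $\mu$ be the kernel of the simply connected cover $G_{\rm sc}\to G_{\rm der}$. There is an exact sequence
\[
0\to\piA_1(G_{\rm sc})\to\piA_1(G)\to\mu\to\piR_0(G_{\rm sc}).
\]
\end{corollaryintro}

One would like to drop the hypothesis in Theorem \ref{thm:main}(b). This is not possible.

\begin{theoremintro}\label{thm:sharp}
There is a central division algebra $D$ of degree $27$ over a field $k$ of characteristic zero such that $\piR_1(\SL_n(D))(k)\neq0$ for all $n\geq1$. For these groups, $\bA_G\to\piA_1(G)$ is not an epimorphism.
\end{theoremintro}

\begin{remarkintro}
If $G$ is isotropic, the singular construction $\Sing G$ is $\A^1$-local \cite{AHW}, so that $\piA_1(G)(F)$ is computed by polynomial loops. Under a condition on the relative root system, Voelkel and Wendt identified it with $H_2(G(F),\Z)$ \cite{VW}. Presentations of such groups go back to Matsumoto, Deodhar \cite{Deodhar} and Rehmann \cite{Rehmann}. If $G$ is anisotropic, all polynomial loops in $G(k)$ are constant, $\Sing G$ is not $\A^1$-local \cite{BS}, and there is no Bruhat decomposition. Thus neither this method nor the cellular method of \cite{MS} applies. The sheaf $\piA_0(G)$ is understood in this case \cite{BS,BHS}, but we know of no earlier computation of $\piA_1(G)$ for general anisotropic groups. Weil restrictions of split groups appear in \cite{Du}, which also reports related work announced by Morel and Sawant.
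\end{remarkintro}

\begin{remarkintro}
For $\A^1$-connected $G$, central extensions of $G$ by $M$ are classified by $H^1(G,M)=\Hom(\piA_1(G),M)$ \cite[\S5.2]{MS}, hence by the group \eqref{eq:A}. For $M=\KM_2$ this group is $H^0(X,\Z)$, in agreement with Brylinski and Deligne \cite{BD}. Other coefficients detect the arithmetic of $X$. For example, $\piA_1({\rm SU}(n))(\R)$ is the subgroup of $K_2(\C)$ fixed by conjugation. The same answer holds for the isotropic groups $\SL_n(\mathbb H)$, $n\geq2$, so \cite[Conjecture 10]{MS} has to be modified (Example \ref{ex:real}).
\end{remarkintro}

\begin{remarkintro}
Two questions remain open. We do not treat positive characteristic: the induction in Theorem \ref{thm:rigid} makes a point of a divisor rational by an \'etale base change, which requires separability. We also do not know whether the map $\piR_2(G)\to\bA_G$ can be nonzero.
\end{remarkintro}

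Here is a sketch of the proof. Since polynomial paths are not available, we use rational ones. Let $\Grat$ be the group of rational maps $\A^1\dashrightarrow G$, let $\Gloc$ be the subgroup of those defined at $0$, and put $Q=\Grat/\Gloc$. The group $\Gloc$ contracts onto $G$, and we show in Section \ref{sec:R} that $\piA_i(\Grat)=\piR_i(G)$. It remains to prove that $Q$ is $\A^1$-simply connected with $\piA_2(Q)=\bA_G$. A degree two cohomology class on $Q$ amounts to a rule which attaches a class with supports to every generically trivialized torsor on a family of lines. In Section \ref{sec:local} we prove that such a rule is determined by its values at a single simple pole, and that these values can be prescribed freely. The difficulty is to control poles which collide. The values at a simple pole form a torsor on the affine Grassmannian. In Section \ref{sec:P1} we classify these torsors by means of the divisor of nontrivial $G$-torsors on $\P^1$, which fibers over $X$.

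Several of these ideas have precedents. Bachmann \cite{BaGr} identified the affine Grassmannian of a split group with its $\mathbb G_m$-loop space. For $M=\KM_2$, the passage between central extensions and factorizable line bundles is due to Gaitsgory \cite{Ga} and to Tao and Zhao \cite{TZ}. Recovering a class supported at a rational point from its transfer along $\P^1$ is a device of Levine, used also in \cite{BaP1}. Semilocal simplices come from the work of Suslin and Levine on the zeroth slice (see \cite{Levine,KL}), and $R$-equivalence over rings is studied in \cite{GS}.

\subsubsection*{\bf Conventions and notation}
The base field $k$ has characteristic zero. Except in Corollary \ref{cor:red}, $G$ is semisimple and simply connected. A space is a simplicial presheaf on $Sm_k$, and $\LA$ is the motivic localization of \cite{MV}. Limits, colimits and mapping spaces are derived. Presheaves are extended to essentially smooth schemes by passage to the limit. Torsors under $G$ are \'etale torsors, and all cohomology is Nisnevich cohomology.

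The letters $M$ and $N$ denote strictly $\A^1$-invariant sheaves. Their cohomology with supports is computed by the Rost--Schmid complex \cite[Chapter 5]{Morel}. In particular these sheaves are unramified, and cohomology with supports vanishes in degrees below the codimension of the support. A \emph{pointed} $N$-torsor on a pointed space is an $N$-torsor trivialized at the base point. We use the following three theorems.
\begin{enumerate}
\item[(GS)] A generically trivial $G$-torsor over a regular semilocal domain containing $k$ is trivial \cite{FP}.
\item[(RR)] For a field $F\supset k$, every $G$-torsor on $\A^1_F$ is pulled back from $F$ \cite{RR}.
\item[(BT)] If $\sO\supset k$ is a henselian discrete valuation ring with fraction field $K$, every element of $G(K)$ has the form $\exp(n_1)\cdots\exp(n_r)\,g$, where the $n_i\in\mathfrak g(K)$ are nilpotent and $g\in G(\sO)$. See \cite[Lemme 4.5]{Gille} for isotropic simple factors. For anisotropic ones, $G(K)=G(\sO)$ by the theorem of Bruhat, Tits and Rousseau \cite{Prasad}.
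\end{enumerate}

\section{Torsors on the projective line}\label{sec:P1}

\subsection{The jumping divisor}
Let $\sB$ be the smooth algebraic stack of $G$-torsors on $\P^1$ with a trivialization at $\infty$. It is pointed by the trivial torsor. Trivializing on a large infinitesimal neighborhood of $\infty$ presents any quasi-compact open substack as the quotient of a smooth scheme by a unipotent group. The quotient map is an $\A^1$-weak equivalence, so we may compute with the Rost--Schmid complex of this scheme.

Over $\bar k$, the $G$-torsors on $\P^1$ are the torsors $P_\lambda$ induced by dominant cocharacters $\lambda$, and $\sB$ is stratified accordingly (see \cite{Ramanathan}). The normal space to the stratum of $\lambda$ is $H^1(\P^1,\ad P_\lambda)$, which has dimension
\[
d(\lambda)=\sum_{\alpha>0}\max(\langle\alpha,\lambda\rangle-1,0).
\]
The open stratum $\lambda=0$ is the base point $\Spec k$.

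\begin{lemma}\label{lem:codim}
Suppose that $G_{\bar k}$ is almost simple, with highest root $\theta$. Then $d(\theta^\vee)=1$, and $d(\lambda)\geq3$ for every other nonzero dominant $\lambda$.
\end{lemma}
\begin{proof}
The first assertion is clear. A nonzero element of the coroot lattice is not minuscule, so it takes a value $\geq2$ on some long root. Thus $\langle\theta,\lambda\rangle\geq2$. If $\langle\theta,\lambda\rangle\geq4$, we are done. If $\langle\theta,\lambda\rangle=3$, the rank is at least $2$, so $\theta$ is a sum of two positive roots. One of them contributes to $d(\lambda)$, and $d(\lambda)\geq3$.

Suppose that $\langle\theta,\lambda\rangle=2$ and that $\lambda'=\lambda-\theta^\vee$ is nonzero. Choose a long root $\beta$ with $\langle\beta,\lambda'\rangle\geq2$. The reflection $s_\theta$ fixes $\lambda'$, so we may assume $\langle\beta,\theta^\vee\rangle\geq0$. Since $\langle\beta,\lambda\rangle\leq2$, we get $\langle\beta,\lambda\rangle=2$ and $\langle\beta,\theta^\vee\rangle=0$. Then $\theta-\beta$ is neither zero nor a root. Hence a chain of roots leading from $\beta$ to $\theta$ by adding simple roots has at least three members, and $\lambda$ takes the value $2$ on each of them.
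\end{proof}

\begin{proposition}\label{prop:B}
We have $\widetilde H^0(\sB,N)=0$ and $\widetilde H^1(\sB,N)\cong H^0(X,N_{-1}(\sO(1)))$. The isomorphism is compatible with morphisms in $N$, with field extensions, and with restriction to a direct factor of $G$.
\end{proposition}
\begin{proof}
Let $\sB'\subset\sB$ be the open substack of torsors whose type in each simple factor of $G_{\bar k}$ is $0$ or $\theta^\vee$. Its complement has codimension $\geq3$ by Lemma \ref{lem:codim}, so we may replace $\sB$ by $\sB'$. The reduced cohomology is then the cohomology with supports in the complement $\sD$ of the base point. This is a divisor with normal crossings, and the first assertion follows.

Over $\bar k$, the normalization $\widetilde\sD$ is the disjoint union, over the simple factors $G_i$, of the smooth substacks on which the $i$-th type is $\theta^\vee$. On the $i$-th piece, the $i$-th summand of the universal adjoint bundle has a canonical line subbundle $\mathcal E$ of degree $2$. Its fiber at $\infty$ is a long root line. This defines a smooth morphism $q:\widetilde\sD\to X$. By the Killing form, the normal bundle $\nu$ of $\widetilde\sD\to\sB$ is the first direct image of $\mathcal E^\vee$ along $\P^1$. Hence $\nu\cong q^*\sO(1)$. These constructions are canonical and descend to $k$.

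Let $\sD^{\rm sm}$ be the smooth locus of $\sD$. Evaluation at $\infty$ maps ${\rm Aut}(P_{\theta^\vee})$ onto the stabilizer of the line $\mathfrak g_\theta$. So each geometric fiber of $\sD^{\rm sm}\to X$ has a single isomorphism class of objects. In a presentation as above, the fibers are therefore homogeneous spaces of a unipotent group, that is, affine spaces. In particular the map has sections locally for the Nisnevich topology. Since $N_{-1}$ is unramified and $\A^1$-invariant, we obtain
\[
H^0(\sD^{\rm sm},N_{-1}(\nu))=H^0(X,N_{-1}(\sO(1))).
\]
The group $H^1_\sD(\sB',N)$ consists of those sections which are killed by the Rost--Schmid differential at the generic points of the crossings. This differential is computed on $\widetilde\sD$. It vanishes, because a section pulled back from $X$ is unramified there. The compatibilities are clear from the construction.
\end{proof}

\subsection{Affine Grassmannians}
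Let $S$ be smooth and let $V\subset\A^1_S$ be open. By a \emph{divisor} in $V$ we mean an effective Cartier divisor which is flat over $S$. For a divisor $Z$, let $\Gr(V,Z)$ be the pointed set of isomorphism classes of $G$-torsors on $V$ with a trivialization on $V-Z$. It satisfies Nisnevich excision.

If $Z$ is finite over $S$, put $\Gr_Z(T)=\Gr(\A^1_T,Z_T)$ for $T\to S$. This is the Beilinson--Drinfeld Grassmannian, an ind-projective ind-scheme over $S$ \cite[\S3]{HR}. We view it as a presheaf on smooth $k$-schemes over $S$. Extending a torsor trivially across $\infty$ defines a map $\beta:\Gr_Z\to\sB$. For $S=\Spec k$ and $Z=\{0\}$ we get the affine Grassmannian $\Gr_G$.

\begin{proposition}\label{prop:Gr}
The map $\beta:\Gr_G\to\sB$ is an $\A^1$-weak equivalence.
\end{proposition}
\begin{proof}
Let $A$ be an essentially smooth henselian local ring, choose a coefficient field $\kappa\subset A$, and let $P\in\sB(A)$. By (RR), $P_\kappa$ is trivial on $\P^1_\kappa-\{0\}$ and on $\P^1_\kappa-\{1\}$. Hence $P$ is trivial over $A[[t]]$. On $\kappa((t))$, a trivialization over $A[[t]]$ differs from one over $\P^1_\kappa-\{0\}$ by some $g\in G(\kappa((t)))\subset G(A((t)))$. Regluing $P$ at $0$ by means of $g$ yields a torsor with trivial closed fiber. This torsor is trivial, since the base point is open in $\sB$. So $P$ is trivial on $\P^1_A-\{0\}$.

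Thus $\beta$ is a Nisnevich torsor under the kernel of $G(-[t^{-1}])\to G$. This group is contracted by the substitution $t^{-1}\mapsto st^{-1}$.
\end{proof}

\begin{corollary}\label{cor:field}
Let $F\supset k$ be a finitely generated field and let $Z\subset\A^1_F$ be a divisor.
\begin{enumerate}
\item[(a)] Every $F$-point of $\Gr_Z$ is joined to the base point by a map $\A^1_F\to\Gr_Z$.
\item[(b)] A pointed $N$-torsor on $\Gr_Z$ has no nontrivial automorphism. It is trivial as soon as it is trivial on $\Gr_z\subset(\Gr_Z)_{F'}$ for all finite extensions $F'/F$ and all $z\in Z(F')$.
\end{enumerate}
\end{corollary}
\begin{proof}
We may assume that $Z$ is reduced, hence \'etale. Then $\Gr_Z=\Gr_H$ for the simply connected group $H=R_{Z/F}G$, whose adjoint variety is $X\times_kZ$. For (a), apply (BT) to $H$ and use the path $s\mapsto\prod\exp(sn_i)$. For (b), apply Propositions \ref{prop:B} and \ref{prop:Gr} to $H$. Restriction to $\Gr_z$ corresponds to restriction of a section to $X\times z$.
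\end{proof}

\section{Cohomology classes supported at poles}\label{sec:local}

\subsection{A see-saw principle}
The smooth model $\sB$ says nothing directly about $\Gr_Z$ where points of $Z$ collide. The following proposition uses properness instead.

\begin{proposition}\label{prop:seesaw}
Let $Z\subset\A^1_S$ be a divisor which is finite over $S$, and let $\sT$ be a pointed $N$-torsor on $\Gr_Z$. If $\sT$ becomes trivial over every finitely generated field $F$ with a map $\Spec F\to S$, then $\sT$ has a unique pointed trivialization.
\end{proposition}
\begin{proof}
The trivializations $\tau_F$ over fields are unique by Corollary \ref{cor:field}(b), hence compatible with field extensions. Given $x:T\to\Gr_Z$, they provide an element $\tau(y)$ of the fiber of $x^*\sT$ at each point $y\in T$. It suffices to show that these elements are the values of a section over $T$. Such a section is then unique and natural in $T$, since $N$ is unramified.

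Suppose that this is known for discrete valuation rings. Then the generic value extends in codimension one, hence over all of $T$. Its value at $y$ is $\tau(y)$, as one sees by descending along a flag of regular divisors in $\Spec\sO_{T,y}$. So we may assume that $T=\Spec\sO$, where $\sO$ is a discrete valuation ring with fraction field $K$ and residue field $\kappa$.

By Corollary \ref{cor:field}(a), there is a map $h:\A^1_K\to\Gr_Z$ with $h(0)=*$ and $h(1)=x_K$. As $\Gr_Z$ is ind-projective, $h$ extends to a surface $\Sigma$ obtained from $\A^1_\sO$ by successively blowing up closed points of the closed fiber. The sections $0$ and $1$ lift to $\Sigma$, and $h$ restricts to $*$ and $x$ on them. The torsor $h^*\sT$ is trivialized by $\tau_K$ on the generic fiber, and by $\tau_\kappa$ on each reduced component of the closed fiber.

For a blow-up $\Sigma''\to\Sigma'$ at a point $p$ with exceptional curve $C$, the sequence
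\[
H^1(\Sigma',N)\to H^1(\Sigma'',N)\oplus H^1(p,N)\to H^1(C,N)
\]
is exact \cite[\S3, Proposition 2.29 and Remark 2.30]{MV}. Therefore $h^*\sT$ descends step by step to $\A^1_\sO$. Since $H^1(\A^1_\sO,N)=0$, it is trivial. Choose a section $\rho$ of $h^*\sT$ which agrees with the given trivialization along the section $0$. On the generic fiber, $\rho-\tau_K\in N(\A^1_K)=N(K)$ vanishes at $0$, so it is zero. The closed points of the sections $0$ and $1$ are joined in the closed fiber by a chain of copies of $\A^1_\kappa$ and $\P^1_\kappa$ meeting at $\kappa$-points. On each of them $\rho-\tau_\kappa$ is constant, hence zero. The restriction of $\rho$ to the section $1$ is the required section.
\end{proof}

\subsection{Local classes}
Fix $M$ and put $N=M_{-1}$. For a divisor $W\subset V$, let
\[
\sK(V,W)=\Map_*\big(V/(V-W),K(M,2)\big).
\]
This is a groupoid, with $\pi_0=H^2_W(V,M)$ and $\pi_1=H^1_W(V,M)$. If $W$ is finite over $S$, it is closed in $\P^1_S$ and misses $\infty$. Excision and forgetting supports then give a transfer
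\[
\sigma:\sK(V,W)\to\Map_*(S_+\wedge\P^1,K(M,2))=K(N,1)(S).
\]
It is an equivalence when $W$ is supported on a section. We need a relative version of this fact.

Suppose that $W=\overline W\cap V$, where $\overline W\subset\A^1_S$ is defined by a monic polynomial $f$ of degree $m\geq1$. We then say that $W$ is \emph{standard of degree $m$}. Let $a\in\sO(S)$ be the mean of the roots of $f$, and let $S_0\subset S$ be the closed subset where $f=(t-a)^m$. A superscript $\circ$ denotes removal of the part lying over $S_0$. Let $S_1\subset S$ be the largest open subset over which $\overline W$ is contained in $V$.

\begin{lemma}\label{lem:square}
The following square, whose vertical maps are given by $\sigma$, is cartesian:
\[
\begin{CD}
\sK(V,W)@>>>\sK(V^\circ,W)\\
@VVV @VVV\\
K(N,1)(S_1)@>>>K(N,1)(S_1^\circ).
\end{CD}
\]
\end{lemma}
\begin{proof}
The square underlies a square of complexes, and we compare the fibers of its rows. The part of $W$ over $S_0$ is $a(S_0\cap S_1)$. By excision, the upper fiber is the cohomology of $\P^1_{S_1}$ with supports in this subset. The lower fiber is the cohomology of the pair $(\P^1_{S_1},\infty)$ with supports in $\P^1_{S_0\cap S_1}$. So the cone is the cohomology of the pair $(\P^1_{S_1}-a,\infty)$ with supports over $S_0$. This pair is isomorphic to $(\A^1_{S_1},0)$, and the cone vanishes by $\A^1$-invariance.
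\end{proof}

\begin{definition}
Let $Z\leq W$ be divisors in $V\subset\A^1_S$. Let $\sC_V$ be the category of pairs $(T,V')$, where $T\to S$ is any morphism of smooth schemes and $V'\subset V_T$ is open. A \emph{local class} is a pointed morphism
\[
c:\Gr(-,Z)\to\sK(-,W)
\]
of presheaves on $\sC_V$. Local classes form a groupoid $\Loc(V)$.

Let $F$ be a finitely generated field and $z\in Z(F)$. By restricting $c$ to a neighborhood of $z$ in $V_F$ which contains no other point of $W_F$, and applying $\sigma$, we get a pointed $N$-torsor $c_z$ on $\Gr_z$. Given a pointed $N$-torsor $\sT$ on $\sB$, we say that $c$ has \emph{level} $\sT$ if $c_z\cong\beta^*\sT$ for all such $F$ and $z$. These local classes form a full subgroupoid $\Loc^\sT(V)$.
\end{definition}

\begin{theorem}\label{thm:rigid}
The groupoid $\Loc^\sT(V)$ is contractible. In other words, there is a local class of level $\sT$, and it is unique up to a unique isomorphism.
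\end{theorem}
\begin{proof}
We use induction on a bound $m$ for the multiplicities of the points of the geometric fibers of $W$. If $m=0$, then $W$ is empty and there is nothing to prove.

\emph{Step 1: $W$ is standard of degree $m$.} For $S'\subset S_1$ open, let $\Tors(S')$ be the groupoid of pointed $N$-torsors on $\Gr_Z$ over $S'$. Lemma \ref{lem:square}, applied to every $(T,V')$, gives a cartesian square of presheaves on $\sC_V$. The functor $(T,V')\mapsto(T^\circ,V'^\circ)$ is right adjoint to the inclusion of the objects lying over $S^\circ$. The functor $(T,V')\mapsto(T_1,V'_{T_1})$ is right adjoint to the inclusion of the objects with $V'\supset\overline W_T$, and on these objects $\Gr(V',Z)=\Gr_Z(T)$. Mapping $\Gr(-,Z)$ into the square, we therefore obtain
\begin{equation}\label{eq:glue}
\Loc(V)\simeq\Loc(V^\circ)\times_{\Tors(S_1^\circ)}\Tors(S_1).
\end{equation}
Let $\Tors^\sT\subset\Tors$ consist of the torsors which become isomorphic to $\beta^*\sT$ over every field. By Proposition \ref{prop:seesaw}, applied to the difference with $\beta^*\sT$, both $\Tors^\sT(S_1)$ and $\Tors^\sT(S_1^\circ)$ are contractible.

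If $c$ has level $\sT$, we claim that $\sigma c$ lies in $\Tors^\sT$. By Corollary \ref{cor:field}(b), it suffices to compare $\sigma c$ and $\beta^*\sT$ on $\Gr_z$, for a point $z\in Z(F)$. A section $x$ of $\Gr_z$ restricts to the base point away from $z$. Since $c$ is natural and pointed, the components of $c(x)$ at the other points of $W_F$ are canonically trivial. So $\sigma c$ restricts to $c_z$, which proves the claim.

Conversely, a point $z\in Z(F)$ over $S_0$ lies over $S_1$ and is the only point in its fiber, so $c_z$ is the corresponding fiber of $\sigma c$. Hence \eqref{eq:glue} restricts to an equivalence
\[
\Loc^\sT(V)\simeq\Loc^\sT(V^\circ)\times_{\Tors^\sT(S_1^\circ)}\Tors^\sT(S_1).
\]
The multiplicities over $S^\circ$ are less than $m$, so $\Loc^\sT(V^\circ)$ is contractible by induction. Thus $\Loc^\sT(V)$ is contractible.

\emph{Step 2: the general case.} Let $w\in W$ lie over $s\in S$. As $k(w)/k(s)$ is separable, there is an \'etale neighborhood $(S',s')$ of $s$ with $k(s')=k(w)$. Let $w'$ be the tautological rational point of $W_{s'}$. After a Nisnevich localization at $s'$, we have $W_{S'}=W'\amalg W''$, where $W'$ is finite over $S'$ with fiber supported at $w'$. Then $V_{S'}-W''$ is a Nisnevich neighborhood of $w$ in $V$, on which $W$ is standard of degree at most $m$.

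Together with $V-W$, these neighborhoods give objects $(S_i,V_i)$ of $\sC_V$ such that $\{V_i\to V\}$ is a Nisnevich covering. The divisor remains standard on all their fiber products. Since $\sK$ satisfies Nisnevich descent, so does $\Loc$. The condition on the level is local, because field-valued points lift to the covering. So $\Loc^\sT(V)$ is a limit of groupoids which are contractible by Step 1 and induction.
\end{proof}

\subsection{The space of polar parts}
For a smooth scheme $T$, put
\[
\Grat(T)=\colim_ZG(\A^1_T-Z),
\]
where $Z$ runs through the divisors in $\A^1_T$. Let $\Gloc(T)\subset\Grat(T)$ be the subgroup obtained from the divisors which miss the zero section, and let $Q=\Grat/\Gloc$.

\begin{theorem}\label{thm:Q}
The space $\Map_*(Q,K(M,2))$ is discrete, and its set of components is naturally isomorphic to $H^0(X,M_{-2}(\sO(1)))$.
\end{theorem}
\begin{proof}
Let $\sC$ be the category of triples $(S,V,Z)$, with $Z$ a divisor in $V\subset\A^1_S$. A morphism $(T,V',W)\to(S,V,Z)$ is a map $T\to S$ such that $V'\subset V_T$ and $Z|_{V'}\leq W$. Both $\Gr$ and $\sK$ are presheaves on $\sC$. We compute the space $\sN$ of pointed morphisms $\Gr\to\sK$ in two ways.

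Let $c\in\sN$. Its restriction to the divisor $\{0\}$ is a pointed $N$-torsor on $\Gr_G$. By Proposition \ref{prop:Gr}, this torsor is $\beta^*\sT$ for a unique $\sT$. For the diagonal $\delta\subset\A^1_{\A^1}$, we have $\Gr_\delta\cong\A^1\times\Gr_G$. The torsor $\sigma c-\beta^*\sT$ on $\Gr_\delta$ is trivial over $0$, hence trivial. It follows that all the local classes induced by $c$ have level $\sT$.

Conversely, given $\sT$, choose a local class of level $\sT$ with $W=Z$ for each object of $\sC$. For a morphism $(T,V',W)\to(S,V,Z)$, the two choices induce two local classes for the pair $Z|_{V'}\leq W$. These are uniquely isomorphic by Theorem \ref{thm:rigid}. By uniqueness, the isomorphisms are compatible with composition, so they define an element of $\sN$. For the same reason, any two elements of level $\sT$ are uniquely isomorphic. Hence $\sN$ is the discrete set $\widetilde H^1(\sB,N)$, which is $H^0(X,M_{-2}(\sO(1)))$ by Proposition \ref{prop:B}.

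For the second computation, let $\mathcal E$ be the category of quadruples $(S,V,Z,x)$ with $x\in\Gr(V,Z)$. The space of all morphisms $\Gr\to\sK$ is
\[
\Map_*\Big(\colim_{\mathcal E}V\Big/\colim_{\mathcal E}(V-Z),\ K(M,2)\Big).
\]
The value of $\colim_{\mathcal E}V$ at $T$ is the nerve of the category of quadruples with a map $T\to V$. Base change to $T$ deforms this category onto the subcategory where $S=T$ and the map is a section $a\in\A^1(T)$. For fixed $a$, the pairs $(V,Z)$ with $V\supset a(T)$ form a cofiltered poset. So the nerve is the set of pairs consisting of a section $a$ and a germ of an element of $\Gr$ along $a$. By translation, $\colim_{\mathcal E}V=\A^1\times Q'$, where $Q'$ is the presheaf of germs along the zero section. In the same way $\colim_{\mathcal E}(V-Z)=\A^1\times *$.

The same computation for the base point of $\Gr$ gives $\A^1/\A^1=*$, so every morphism is canonically pointed. Thus $\sN\simeq\Map_*(Q',K(M,2))$. Finally, $Q\to Q'$ is bijective on local schemes by (GS).
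\end{proof}

\section{Higher $R$-equivalence}\label{sec:R}

For a local ring $A$, let $\hD^n_A$ be the semilocalization of $\Delta^n_A$ at the vertices of its closed fiber. For any ring $A$, let $A(t)$ be the localization of $A[t]$ at the primitive polynomials, that is, those whose coefficients generate the unit ideal. Put $\sW=\Sing\Grat$. If $A$ is an essentially smooth local ring, then $\sW(A)=G(A[\Delta^\bullet](t))$.

\subsection{Comparison of simplices}
Let $A\supset k$ be a local ring. Call an open subset of an affine space over $A$ \emph{large} if it meets the closed fiber. Call a cosimplicial $A$-scheme $E^\bullet$ \emph{admissible} if every $E^n$ is a cofiltered intersection of large affine open subsets, and $U(E^\bullet)$ is contractible for every large $U$.

\begin{lemma}\label{lem:adm}
A morphism of admissible cosimplicial schemes induces a weak equivalence on $G$-valued points. The following are admissible:
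\begin{enumerate}
\item[(a)] $\hD^\bullet_B$, where $B$ is the local ring of an affine space over $A$ at a point of its closed fiber;
\item[(b)] $\Spec A[\Delta^\bullet](t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The factorizations of a map $E^n\to G$ through large open subsets form a cofiltered category. Hence $G(E^\bullet)\simeq\colim_{U\to G}U(E^\bullet)$, where the colimit is over the category of large $U$ with a map to $G$. This proves the first assertion.

In both examples $\sO(E^\bullet)$ is an algebra over the contractible simplicial ring $A[\Delta^\bullet]$, so it is contractible. Let $U\subset\A^m_A$ be large. A map $\partial\Delta[n]\to U(E^\bullet)$ therefore has a filler $f:E^n\to\A^m_A$.

In case (a), $U(B)$ is nonempty. For $n\geq1$ the filler lands in $U$, since its vertices do.

In case (b), let $b$ be the product of the barycentric coordinates. Choose a primitive polynomial $h$ such that $U\supset\{h\neq0\}$. Replace $f=(f_i)$ by $(f_i+bt^{e_i})$, with $0\ll e_1\ll\dots\ll e_m$. This does not change $f$ on the boundary. Over a point of $\Delta^n_A$ where $b\neq0$, the $i$-th coordinate now has degree $e_i$ in $t$. The monomials of $h$ then have distinct degrees, so $h(f)\neq0$. Thus the new filler lands in $U$.
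\end{proof}

In particular, for essentially smooth local $A$ we have weak equivalences
\begin{equation}\label{eq:zigzag}
\sW(A)\xrightarrow{\ \simeq\ }G(\hD^\bullet_{A(t)})\xleftarrow{\ \simeq\ }G(\hD^\bullet_A).
\end{equation}
They are compatible with passage to the fraction field and with field extensions.

\subsection{Birational invariance}
The next proof uses a presentation argument of the kind introduced by Ojanguren and Gabber (see \cite{CTO}).

\begin{lemma}\label{lem:bir}
Let $A$ be the local ring at a rational point of a smooth variety over a field $\kappa\supset k$, and let $K$ be its fraction field. Then $G(\hD^\bullet_A)\to G(\hD^\bullet_K)$ is a weak equivalence.
\end{lemma}
\begin{proof}
We must show that $C(A)=G(\hD^\bullet_K)/G(\hD^\bullet_A)$ is contractible. For a local ring of affine space this follows from Lemma \ref{lem:adm}(a), applied over $\kappa$.

In general, write $A=\sO_{Y,y}$ with $Y$ an integral projective variety of dimension $d$. For a proper closed subset $Y'\subset Y$, consider the closed subsets $\overline Z\subset Y\times\Delta^n$ whose fiber over every vertex is contained in $Y'$. Let $Z$ be the trace of $\overline Z$ on $\hD^n_A$. The sets $G(\hD^n_A-Z)/G(\hD^n_A)$ form a filtered system, and their union is the set of $n$-simplices of a simplicial subset $C_{Y'}\subset C(A)$. As $C(A)$ is the filtered union of the $C_{Y'}$, it suffices to show that each inclusion $C_{Y'}\to C(A)$ is null-homotopic.

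A general linear subspace of codimension $d$ through $y$ is transversal to $Y$ at $y$, meets $Y$ in a finite set, and meets $Y'$ at most in $y$. Project from a hyperplane of this subspace which is disjoint from $Y$. This gives a finite map $\pi:Y\to\P^d$, \'etale at $y$, with $\pi^{-1}(\pi(y))\cap Y'\subset\{y\}$. Let $A_0$ be the local ring of $\P^d$ at $\pi(y)$.

For $\overline Z$ as above, its base change to $\hD^n_{A_0}$ is finite over $\hD^n_{A_0}$. The fiber over the closed point $(\pi(y),v)$, with $v$ a vertex, is either empty or the reduced rational point $(y,v)$. So this base change equals $Z$, and by Nakayama's lemma it maps isomorphically onto a closed subscheme $Z_0\subset\hD^n_{A_0}$. The preimage of $Z_0$ in $\hD^n_A$ is the disjoint union of $Z$ and another closed subscheme. The latter contains no closed point, so it is empty. Nisnevich excision and (GS) now show that
\[
G(\hD^n_{A_0}-Z_0)/G(\hD^n_{A_0})\to G(\hD^n_A-Z)/G(\hD^n_A)
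\]
is bijective. The formation of $Z_0$ commutes with unions and with simplicial operators. Hence $C_{Y'}$ is the isomorphic image of a simplicial subset of $C(A_0)$. Its inclusion in $C(A)$ thus factors through the contractible set $C(A_0)$.
\end{proof}

\begin{proposition}\label{prop:Grat}
For all $i\geq0$ we have $\piA_i(\Grat)=\piR_i(G)$.
\end{proposition}
\begin{proof}
An essentially smooth henselian local ring $A$ is a filtered colimit of rings as in Lemma \ref{lem:bir}, with $\kappa$ a coefficient field. By \eqref{eq:zigzag}, $\sW(A)\to\sW({\rm Frac}\,A)$ is a weak equivalence. On the small Nisnevich site of a smooth scheme, the presheaf $Y\mapsto\prod_{\eta\in Y^{(0)}}\sW(\eta)$ satisfies descent. It is therefore the Nisnevich localization of $\sW$. It is $\A^1$-invariant, because $\sW(F)\simeq\sW(F(u))$ by Lemma \ref{lem:adm}(a) and \eqref{eq:zigzag}. So it is $\LA\Grat$.
\end{proof}

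In particular the birational sheaves $\piR_i(G)$ are $\A^1$-invariant. Nisnevich torsors under them are trivial, since they are generically trivial. So these sheaves are strongly $\A^1$-invariant.

Part (a) of the next proposition is essentially due to Balwe, Hogadi and Sawant \cite{BS,BHS}. We include a proof in the form that we need.

\begin{proposition}\label{prop:pi0}
\begin{enumerate}
\item[(a)] The map $\piA_0(G)\to\piR_0(G)$ is an isomorphism.
\item[(b)] If $G$ is $\A^1$-connected, then $\piR_i(G)=0$ for all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The map is onto on stalks, since $\pi_0G(\hD^\bullet_A)$ is a quotient of $G(A)$. Let $F$ be a field and let $\gamma\in G(F(t))$ be defined at $0$ and $1$. Let $z\in\A^1_F$ be a pole of $\gamma$. By (BT), $\gamma$ is $\A^1$-homotopic, over the fraction field of $\sO^h_z$, to an element of $G(\sO^h_z)$. By Nisnevich excision, $\gamma$ extends to a point of $\LA G(\A^1_F)\simeq\LA G(F)$. So $\gamma(0)$ and $\gamma(1)$ have the same class in $\piA_0(G)(F)$.

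Since $G(F)\to\piA_0(G)(F)$ is onto, the fiber of $\LA G\to\piR_0(G)$ is connected on fields. This fiber is $\A^1$-local, so it is connected by \cite[Lemma 6.1.3]{MorelConn}.

(b) By (a), the generic point of $G$ is $R$-equivalent to $1$. So there are a dense open $U\subset G$ and a rational map $\gamma:G\times\A^1\dashrightarrow G$, defined along $U\times\{0,1\}$, with $\gamma(u,0)=1$ and $\gamma(u,1)=u$. A simplex of $U(\hD^\bullet_F)\times\Delta[1]$ gives a map $\hD^n_F\to U\times\A^1$ which sends the vertices to $U\times\{0,1\}$. It can therefore be composed with $\gamma$. This defines a null-homotopy of the inclusion $U(\hD^\bullet_F)\to G(\hD^\bullet_F)$. As $G(F)$ is Zariski dense, every finite subcomplex of $G(\hD^\bullet_F)$ has a translate in $U(\hD^\bullet_F)$. Hence $G(\hD^\bullet_F)$ is contractible.
\end{proof}

\section{The main theorem, examples and sharpness}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:red}}

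\begin{proof}[Proof of Theorem \ref{thm:main}]
The homotopy $g(t)\mapsto g(st)$ shows that $G\to\Gloc$ is an $\A^1$-weak equivalence. So $\piA_0(\Gloc)$ is strongly $\A^1$-invariant by Proposition \ref{prop:pi0}(a). By \cite[Theorem 6.50]{Morel}, the principal fibration $\Gloc\to\Grat\to Q$ is then an $\A^1$-fiber sequence. With Proposition \ref{prop:Grat}, we get an exact sequence
\[
\piR_2(G)\to\piA_2(Q)\to\piA_1(G)\to\piR_1(G)\to\piA_1(Q)\to\piA_0(G)\xrightarrow{\simeq}\piR_0(G)\twoheadrightarrow\piA_0(Q).
\]
Thus $Q$ is $\A^1$-connected, and $\piA_1(Q)$ is a quotient of the abelian sheaf $\piR_1(G)$. In particular $\piA_1(Q)$ is strictly $\A^1$-invariant \cite[Theorem 5.46]{Morel}. By Theorem \ref{thm:Q},
\[
\Hom(\piA_1(Q),M)=\pi_1\Map_*(Q,K(M,2))=0
\]
for all $M$, so $\piA_1(Q)=0$. Consequently,
\[
\Hom(\piA_2(Q),M)=\pi_0\Map_*(Q,K(M,2))=H^0(X,M_{-2}(\sO(1))),
\]
and $\piA_2(Q)\cong\bA_G$ by \eqref{eq:A}. This gives the exact sequence in (a). The last assertion of (a) follows because contraction is exact and kills birational sheaves. Part (b) follows from Proposition \ref{prop:pi0}(b).
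\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:red}]
The functor $\LA$ is obtained by iterating $\Sing$ and Nisnevich localization. Both preserve the fiber of a map to an $\A^1$-local space, so $\LA$ does too. Apply this to the fiber sequences
\[
G_{\rm der}\to G\to G/G_{\rm der}\qquad\text{and}\qquad G_{\rm sc}\to G_{\rm der}\to B_{\text{\'et}}\mu .
\]
Their bases are $\A^1$-local \cite[\S4]{MV}. The first gives $\piA_1(G)=\piA_1(G_{\rm der})$. The second gives the exact sequence, in view of Proposition \ref{prop:pi0}(a).
\end{proof}

\subsection{Zero-cycles and examples}

\begin{proposition}\label{prop:cycles}
The sheaf $\bA_G$ is the degree zero part of a homotopy module, and its sections over fields are given by \eqref{eq:cycles}.
\end{proposition}
\begin{proof}
Let $E=\sO(1)\oplus\sO$. The Thom space $Th(E)$ is $\A^1$-simply connected, and $\widetilde H^2(Th(E),M)$ is the group \eqref{eq:A}. So $\bA_G=\piA_2(Th(E))$. The $\P^1$-Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH} implies the following in characteristic zero: for the Thom space $\mathcal X$ of a vector bundle of rank $r\geq2$, the map $\mathcal X\to\Omega_{\P^1}\Sigma_{\P^1}\mathcal X$ is an isomorphism on $\piA_r$ (see also \cite{BaP1}). Thus $\bA_G$ is the lowest $\P^1$-stable homotopy sheaf of $Th(E)$.

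Now apply Atiyah duality and Morel's computation of the zeroth stable stem. A component $X'$ of dimension $d$ contributes $H^d(X'_F,\KMW_{d+2}(\omega_{X'}\otimes\sO(1)))$ to $\bA_G(F)$. The Rost--Schmid complex identifies the sum of these groups with \eqref{eq:cycles}.
\end{proof}

\begin{example}
Let $G$ be split and almost simple. A section of $M_{-2}(\sO(1))$ on $X$ restricts on the big cell to a constant $m\in M_{-2}(k)$. The trivialization of $\sO(1)$ on the big cell has multiplicity $\langle\theta,\alpha^\vee\rangle$ along the Schubert divisor of a simple root $\alpha$. The residue of $m$ along this divisor is zero if the multiplicity is even, and is $\eta m$ up to a unit if it is odd. All multiplicities are even exactly when $G$ is of symplectic type. So $\bA_G=\KMW_2$ in that case, and $\bA_G=\KM_2$ otherwise. This recovers \cite[Theorem 1]{MS} in characteristic zero.
\end{example}

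\begin{example}\label{ex:real}
Let $G$ be an absolutely almost simple, $\A^1$-connected group over $\R$ with $X(\R)=\emptyset$. Examples are the compact groups ${\rm SU}(n)$, ${\rm Sp}(n)$ and $G_2$, as well as $\SL_n(\mathbb H)$. By \eqref{eq:cycles}, the transfer $K_2(\C)=\bA_G(\C)\to\bA_G(\R)$ is onto. It is invariant under the conjugation $c$, and its composite with restriction is $1+c$. Since $K_2(\C)$ is uniquely divisible, we obtain
\[
\piA_1(G)(\R)\cong K_2(\C)^{c=1}.
\]
This group is divisible, whereas $\KM_2(\R)$ and $\KMW_2(\R)$ are not.
\end{example}

\subsection{Proof of Theorem \ref{thm:sharp}}
Let $F=\mathbb Q_3(\zeta_3)$, and choose $a_1,a_2,a_3\in F^\times$ which are independent modulo cubes. Let $L$ be generated over $F$ by their cube roots, and put $\Pi={\rm Gal}(L/F)\cong(\Z/3)^3$. Set
\[
k=F((x_1))((x_2))((x_3)),\qquad D=(a_1,x_1)_3\otimes(a_2,x_2)_3\otimes(a_3,x_3)_3 .
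\]
The algebra $D$ is a division ring of iterated twisted Laurent series over $L$ in three commuting variables. Taking leading terms retracts $D^\times$ onto $\Lambda=L^\times\rtimes\Z^3$, where $\Z^3$ acts through a surjection onto $\Pi$. For a cubic subextension $L'$ of $L/F$, let $D'\subset D$ be its centralizer. It is Morita equivalent to $D\otimes_FL'$, and $K_2(D')\to K_2(D)$ corresponds to the transfer.

\begin{lemma}\label{lem:psi}
There is a surjection $\psi:K_2(D)\to\F_3$ which vanishes on the image of $K_2(D')$ for every $L'$.
\end{lemma}
\begin{proof}
Consider the composite of surjections
\[
H_2(D^\times,\Z)\to H_2(\Lambda,\Z)\to H_1(\Z^3,L^\times)\to H_1(\Pi,L^\times)\cong H_3(\Pi,\Z)\to\F_3 .
\]
The second map comes from the spectral sequence of the split extension $\Lambda$. The isomorphism is Tate's, given by the fundamental class of $L/F$, and it commutes with corestriction. The last map is evaluation on the product of three independent characters of $\Pi$. Since $3$ is odd, this product vanishes on every proper subgroup. So the composite vanishes on $H_2$ of the preimage in $D^\times$ of any proper subgroup of $\Pi$.

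Realize the composite by a central extension $\widetilde D$ of $D^\times$ by $\F_3$. Two elements of $D^\times$ generate a proper subgroup of $\Pi$, so commuting elements have commuting lifts. By Rehmann's theorem \cite{Rehmann}, $K_2(D)$ is, naturally in $D$, the kernel of the map $U_D\to[D^\times,D^\times]$, $c(u,v)\mapsto[u,v]$. Here $U_D$ is presented by the relation $c(u,1-u)=1$ and two identities which hold for commutators in any group. Taking commutators of lifts thus gives a surjection $U_D\to[\widetilde D,\widetilde D]$. It maps $K_2(D)$ onto $[\widetilde D,\widetilde D]\cap\F_3=\F_3$. It maps $K_2(D')$ into the image of $H_2(D'^\times,\Z)$, which is zero.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $E/k$ be a finite extension, $e,e'\in E^\times$ and $v\in K_0(D_E)$. Then $\psi$ vanishes on $\Tr_{E/k}(\{e,e'\}\cdot v)$.
\end{lemma}
\begin{proof}
The field $E$ is henselian for a valuation of rank $3$, with residue field $\bar E\subset E$ finite over $F$. Its $1$-units form a uniquely divisible group. After modifying $e$ and $e'$ by $1$-units, we may therefore assume that each has a power in the group generated by $\bar E^\times$ and the $x_i$. By the projection formula, we may then assume that $E=\bar Ek(e,e')$. The group generated by $\bar E^\times$, the $x_i$, $e$ and $e'$ contains no nontrivial $1$-unit. So the value group $\Gamma_E\cong\Z^3$ is generated by the values of $e$, $e'$ and the $x_i$. In particular, the values of the $x_i$ do not all lie in $3\Gamma_E$.

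Write $E=\bar E((y_1))((y_2))((y_3))$. Then $D_E$ is Brauer equivalent to $D_0\otimes\bigotimes_j(b_j,y_j)_3$, where $D_0$ is defined over $\bar E$ and the $b_j$ are monomials in the $a_i$. By the above, some $b_j$ is not a cube in $F$. Take the largest such $j$ and put $L'=F(\sqrt[3]{b_j})$. Either $L'$ embeds in $E$, or Witt's index formula for Laurent series fields gives ${\rm ind}(D_E)=3\,{\rm ind}(D_{EL'})$. In both cases the transfer $K_0(D_{E\otimes_FL'})\to K_0(D_E)$ is onto. By the projection formula, our element is a transfer from $K_2(D\otimes_FL')$. Now apply Lemma \ref{lem:psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $G=\SL_n(D)$. The simplicial group $\GL_n(D)(\hD^\bullet_k)$ is contractible by Lemma \ref{lem:adm}(a), and its image under the reduced norm does not depend on $n$. So $\piR_1(G)(k)$ does not depend on $n$, and we may take $n$ large.

The $K$-theory of $D\otimes-$ is an $\A^1$-local space. This gives a morphism from $\piA_1(G)$ to the sheaf associated with $K_2(D\otimes-)$. Since $K_2(D)=\pi_1\GL(D[\Delta^\bullet])$, the composite
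\[
\piA_1(G)(k)\to K_2(D)\xrightarrow{\ \psi\ }\F_3
\]
is onto for large $n$. By Theorem \ref{thm:main}(a), it remains to show that it vanishes on $\bA_G(k)$.

By \eqref{eq:cycles}, $\bA_G(k)$ is generated by transfers of symbols $(u)(u')$. The transfer of $(1+t(u-1))(u')$ is a section over $\hD^1_k$ which joins such a generator to $0$. So the image of $\bA_G(k)$ in $K_2(D)$ consists of differences $\omega(1)-\omega(0)$, where $\omega\in K_2(D_{k(t)})$ is unramified at $0$ and $1$.

By the localization sequence for $\A^1_k$, such an $\omega$ is, up to a constant, a sum of transfers of elements $\{t-z\}\cdot d$ with $z\neq0,1$ and $d\in K_1(D_{k(z)})$. Hence $\omega(1)-\omega(0)$ is a sum of transfers of elements $\{(z-1)/z\}\cdot d$. Each $d$ is represented by an element of a division algebra, which lies in a commutative subfield $E$. So $d$ is the transfer of $\{e'\}\cdot v$ for some $e'\in E^\times$ and $v\in K_0(D_E)$. Lemma \ref{lem:kill} completes the proof.
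\end{proof}

\end{document}
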